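\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathbb A}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\diag}{\operatorname{diag}}\newcommand{\ff}{\mathbf f}
\newcommand{\Pf}{\noindent\textbf{Proof:} }
\newcommand{\EndProof}{\hfill$\square$\medskip}
\numberwithin{equation}{section}

\begin{document}
\title{The Convolution of a Cusp Form of Half-Integral Weight with a Cusp Form on GL$(3)$ or GL$(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We convolve an arbitrary holomorphic cusp form of half-integral weight with an arbitrary cuspidal representation of GL$(3)$ over $\Q$. The resulting Dirichlet series is meromorphic in the whole plane, and its smoothed coefficient sums have square-root cancellation. For GL$(4)$ we obtain a power saving. The kernel in both cases is the theta function on the double cover of GL$(3)$. All results are unconditional.
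\end{abstract}
\maketitle

\section{Introduction}

Quadratic Dirichlet L-functions occur in the Fourier coefficients of Eisenstein series of half-integral weight, and Goldfeld--Hoffstein \cite{GH} used this to compute their mean values. The residues of these Eisenstein series are theta functions, which Shimura \cite{S} used to study the symmetric square L-function. Kazhdan--Patterson \cite{KP} constructed theta functions on covers of GL$(r)$. With these, Patterson--Piatetski-Shapiro \cite{PPS}, Bump--Ginzburg \cite{BG} and Takeda \cite{T} carried Shimura's integral to higher rank. More recently, Karasiewicz \cite{K} computed the Fourier coefficients of the Eisenstein distribution on the double cover of SL$(3)$ over $\Q$, with its residual theta function in view.

Let $c(m)$ be the normalized coefficients of a form $f$ of half-integral weight, and let $\lambda_\pi(m)$ be those of a cuspidal representation $\pi$ of GL$(r)$. Both lines of work lead to the sums
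\begin{equation}\label{sum}
\sum_{m\geq1}\lambda_\pi(m)c(m)\rho(m/X),\qquad \rho\in C_c^\infty(\R_{>0}),
\end{equation}
whose trivial bound is $X^{1+\varepsilon}$. For $r\le2$ the methods of Hecke and Rankin--Selberg apply. For $r=3$ the associated Dirichlet series is understood in two cases. If $f$ is a theta function, it is the symmetric square of \cite{PPS}. If $f$ is an Eisenstein series, it is the double Dirichlet series of quadratic twists of Bump--Friedberg--Hoffstein \cite{BFH}; see also \cite{KL}. Both treatments rely on a formula for $c(m)$. A general cusp form has no such formula, and we know of no earlier continuation in that case. The closest construction we know is that of Friedberg--Ginzburg \cite{FG}, who convolve $f$ with the quartic theta function on GL$(3)$.

This paper treats every holomorphic cusp form $f$. Let $\chi$ be its character. For $r=3$, Theorem \ref{thm:cont} shows that
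\begin{equation}\label{D}
D(s)=\sum_{m\geq 1}\ \sum_{(n,S)=1}\frac{A(m,n^2)\,c(m)\,\chi(n)^2\,n}{(mn^4)^s}
\end{equation}
is meromorphic on $\mathbb C$ and holomorphic for $\operatorname{Re}s\ge\frac12$, and that its smoothed coefficient sums are $o(X^{1/2})$. Here $A(m,n)$ are the Fourier coefficients of $\pi$, and $S$ is the set of bad primes. Theorem \ref{thm:47} removes the sum over $n$ and bounds \eqref{sum} by $X^{4/7+\varepsilon}$. For $r=4$, Theorem \ref{thm:GL4} bounds \eqref{sum} by $X^{1-\delta}$ for an absolute $\delta>0$. The Ramanujan conjecture is not assumed.

Our integral has the shape of the one in \cite{PPS} and unfolds in the same way, although the result is no longer Eulerian. The estimates come from Bessel's inequality. The maximal parabolic subgroups of GL$(3)$ are not self-associate, so Langlands' inner product formula has a single term. This gives square-root cancellation with enough uniformity in the level to sieve. For GL$(4)$ we combine the same kernel with the unipotent averaging of Venkatesh \cite{V}.

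The results stop short of the main open problem in this area. An asymptotic formula for the first moment of quadratic twists on GL$(4)$ would need an exponent below $3/4$ in the Eisenstein case of \eqref{sum}, and we do not reach this. We also do not compute the local factors in the functional equation of our integral.

Section \ref{sec:not} fixes notation and recalls the properties of the theta function. Section \ref{sec:const} studies the constant term of its product with a cusp form: Proposition \ref{bessel} bounds it and Proposition \ref{unfold} computes it. Section \ref{sec:conv} proves the three theorems.

\section{Notation}\label{sec:not}

\subsection{GL$(3)$ and its Double Cover}

Let $\psi$ be the standard character of $\Q\backslash\A$, with $\psi_\infty(x)=e^{2\pi ix}$. Let $G=\GL_3$, with center $Z$, and put $K_p=G(\Z_p)$. Embed $H=\GL_2$ in the upper left corner, and let $N_H$ be its upper unipotent subgroup. For a column $x$ of length two, write
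\[
u(x)=\begin{pmatrix}1_2&x\\0&1\end{pmatrix},\qquad \bar u(x)={}^\intercal u(x),\qquad a(y)=\diag(y,1,1),\qquad d(t)=\diag(t,t,1).
\]
Put $U=\{u(x)\}$, $Q=UH$ and $P=ZQ$. A left Haar measure on $Q$ is $d_\ell q=|\det h|^{-1}du\,dh$. For a group $J$ we write $[J]=J(\Q)\backslash J(\A)$. We set
\[
F_U(g)=\int_{[U]}F(ug)\,du,\qquad F_\psi(g)=\int_{(\Q\backslash \A)^2}F(u(x)g)\psi(-x_2)\,dx .
\]

Let $\widetilde G$ be the untwisted double cover of \cite{KP}; see \cite[\S1]{T}. It splits compatibly over $G(\Q)$, over unipotent subgroups, and over $K_p$ for odd $p$. The standard section is a homomorphism on the matrices $a(y)$ and on the squares of diagonal matrices, and we use it to view these in $\widetilde G$. The group $\widetilde Z$ is central.

\subsection{Cusp Forms}

Let $f(z)=\sum c(m)m^{(\kappa-1)/2}e^{2\pi imz}$ be a cusp form of weight $\kappa\in\frac12+\Z$ and character $\chi$ on $\Gamma_0(4N)$. Let $\pi$ be a unitary cuspidal representation of $\GL_r(\A)$, with $r=3$ or $4$ and $L(s,\pi)=\sum\lambda_\pi(m)m^{-s}$. Let $S$ be the set of primes dividing $4N$ or the conductor of $\pi$. Implied constants may depend on $f$, $\pi$, the test functions and $\varepsilon$.

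Let $\ff$ be the genuine cusp form on $\widetilde H(\A)$ attached to $\overline{f(-\bar z)}$, as in \cite{GPS}. It is right invariant under $a(\widehat\Z^\times)$ and under $H(\Z_p)$ for $p\notin S$. For such $p$, the central element $d(p^2)\in \widetilde H(\Q_p)$ acts by $\bar\chi(p)^2$. For $m\in\Q_{>0}$ and $\det h_\infty>0$, its Whittaker function satisfies
\begin{equation}\label{Wf}
W_\ff(a(m)_{\rm fin}h_\infty)=\overline{c(m)}\,m^{-1/2}\,W_\kappa(h_\infty).
\end{equation}
Here $c(m)=0$ for $m\notin \Z$, and $W_\kappa$ is the nowhere vanishing function of weight $\kappa$ with $W_\kappa(a(y))=y^{\kappa/2}e^{-2\pi y}$. The left side is zero if $\det h_\infty<0$.

For $(n,S)=1$ define $A(m,n)$ multiplicatively, with $A(m,1)=\lambda_\pi(m)$. For $p\notin S$, let $A(p^i,p^j)$ be the Schur polynomial of the partition $(i+j,j)$ in the Satake parameters of $\pi_p$. It is zero if $i<0$ or $j<0$. Rankin--Selberg theory \cite{JS1} gives
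\begin{equation}\label{RS}
\sum_{mn^2\le X}|A(m,n)|^2\ll X^{1+\varepsilon},\qquad \sum_{m\le X}|c(m)|^2\ll X .
\end{equation}
By Cauchy--Schwarz it follows that, for $Y\ge1$,
\begin{equation}\label{tail}
\sum_{mn^4\le X,\ n\ge Y}n\,|A(m,n^2)c(m)|\ll X^{1+\varepsilon}Y^{-1/2}.
\end{equation}
In particular \eqref{D} converges absolutely for $\operatorname{Re}s>1$.

\subsection{The Theta Function}

We collect the facts we need from \cite{KP,BG,T}.

\begin{proposition}\label{theta}
There is a genuine automorphic form $\theta$ on $\widetilde G(\A)$, with unitary central character and invariant under $K_p$ for all odd $p$, with the following properties.
\begin{enumerate}
\item The form $\theta$ and its derivatives lie in $L^2\cap L^3$ modulo the center.
\item We have $\theta_\psi(1)\ne0$, and $\theta_\psi(n\,a(y)g)=|y|^{1/2}\theta_\psi(g)$ for $n\in N_H(\A)$ and $y\in\A^\times$.
\item We have $\theta_\psi(g)=\theta_\psi(g_2g_\infty)\prod_{p\text{ odd}}\theta_p(g_p)$. The value $\theta_p(d(p^{j}))$ is $p^{-j/2}$ if $j\ge0$ is even, and is zero otherwise.
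\item For $\sigma\in\widetilde{\mathrm{SO}}(3)$ and real $t>0$, we have $\theta_\psi(d(t^2)\sigma)=t\,\phi_\sigma(t)$, where $\phi_\sigma$ varies in a finite dimensional space of Schwartz functions.
\end{enumerate}
\end{proposition}

\Pf Let $\Theta$ be the exceptional representation of \cite[\S II.2]{KP}. Normalize it so that the squares in the torus act on its Borel constant term by $\delta_B^{1/4}$. Its forms are then $O(\delta_B^{1/4})$ on Siegel sets, which gives (1).

The representation $\Theta$ is not generic \cite[\S I.3]{KP}. Hence $\theta_\psi$ is the Whittaker coefficient of the constant term of $\theta$ along the parabolic subgroup of type $(1,2)$. On the lower $\widetilde{\GL}_2$, this constant term generates the even Weil representation twisted by $|\det|^{-1/4}$. That representation has a unique Whittaker model \cite{GPS}. So $\theta_\psi$ is factorizable, and $a(y)$ acts on the left by $|y|^{1/2}$ times a quadratic Hecke character unramified at the odd primes. We remove this character by twisting $\Theta$.

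Finally, $d(t^2)=t\cdot a(t)\diag(1,t,t^{-1})$. In the Schr\"odinger model this element acts by $\phi(x)\mapsto|t|\phi(tx)$, and the Whittaker functional is $\phi\mapsto\phi(1)$. At an odd prime the spherical vector is the characteristic function of $\Z_p$, and its Whittaker function vanishes at odd powers of $p$. This gives (3) and (4).\EndProof

\subsection{A Hecke Identity}

Let $r=3$, and let $\omega$ be the central character of $\pi$. Let $k_1k_2$ be squarefree and prime to $S$. Define $A_{k_1,k_2}(m,n)$ by replacing the local factor $A(p^i,p^j)$ of $A(m,n)$ with
\[
A(p^{i+1},p^{j-1})+A(p^{i-1},p^j)\quad\text{if }p\mid k_1,\qquad A(p^i,p^{j-1})\quad\text{if }p\mid k_2 .
\]

\begin{lemma}\label{hecke}
If $k$ is squarefree and prime to $S$, then
\[
A(m,k^2n)=\sum_{k=k_0k_1k_2}\gamma\,A_{k_1,k_2}(m,n),\qquad \gamma=\mu(k_1)A(1,k_0^2)A(1,k_1)\,\omega(k_1k_2^2).
\]
\end{lemma}

\Pf It suffices to take $k=p$. Let $\alpha_1,\alpha_2,\alpha_3$ be the Satake parameters, which we may assume distinct by continuity. Put $\beta_l=\omega(p)/\alpha_l$, and let $s_{a,b}$ be the Schur polynomial of $(a,b)$. The claim is that, for $a\ge b\ge0$,
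\[
s_{a+2,b+2}=h_2(\beta)s_{a,b}-h_1(\beta)\,\omega(p)(s_{a,b-1}+s_{a-1,b})+\omega(p)^2s_{a-1,b-1},
\]
where $h_j$ is the complete symmetric polynomial. Weyl's formula writes $s_{a,b}$ as a fixed linear combination of the monomials $\alpha_i^a\alpha_j^b$ with $i\neq j$. It remains valid, with value zero, when $b=-1$ or $a=b-1$. For such a monomial, with $\{i,j,l\}=\{1,2,3\}$, the claim reads
\[
\beta_l^2=h_2(\beta)-h_1(\beta)(\beta_i+\beta_j)+\beta_i\beta_j.
\]
This is the coefficient of $x^2$ in $(1-\beta_lx)^{-1}=(1-\beta_ix)(1-\beta_jx)\sum_n h_n(\beta)x^n$.\EndProof

\section{The Constant Term}\label{sec:const}

For a genuine function $F$ that is left invariant under $Q(\Q)$, and for $w\in C_c^\infty(\R_{>0})$, put
\[
\mathcal P(F,w)=\int_{[H]}F_U(h)\,\overline{\ff(h)}\,w(|\det h|)\,|\det h|^{-1/2}\,dh .
\]

\subsection{Bessel's Inequality}

\begin{proposition}\label{bessel}
Let $T\supset S$ be a finite set of primes, and let $\Lambda\subset\prod_{p\in T}\Z_p^2$ be an open subgroup of index $I$. Let $F$ be a smooth genuine function on $G(\Q)\backslash\widetilde G(\A)$ of uniform moderate growth, with a unitary central character. Suppose that $F$ is right invariant under $\bar u(\Lambda)$ and under $K_p$ for $p\notin T$. Then
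\[
|\mathcal P(F,w)|\ll_f I^{1/2}\prod_{p\in T}\Big(1+\frac1p\Big)\,\|F\|_{(2)}\,\|w\|_{L^2(dy/y)},
\]
where $\|F\|_{(2)}$ is the Archimedean $L^2$-Sobolev norm of order two.
\end{proposition}

\Pf Let $\omega_F$ be the central character. Let $\beta$ be a test function on $\R^2\times\prod_{p\in T}\Q_p^2$. For $z\in\widetilde Z(\A)$, $u\in U(\A)$, $h\in\widetilde H(\A)$ and $\sigma\in\prod_{p\notin T}K_p$, put
\[
\xi(zuh\,\bar u(x)\sigma)=\omega_F(z)\,\ff(h)\,\overline{w(|\det h|)}\,|\det h|^{1/2}\beta(x),
\]
and put $\xi=0$ elsewhere. Let $E(g)=\sum_{\gamma\in P(\Q)\backslash G(\Q)}\xi(\gamma g)$. The sum of absolute values is dominated by the number of lattice points in a fixed ball. This is square integrable on the space of unimodular lattices in $\R^3$ \cite{R}, so the integrals below converge absolutely.

We claim that $E_U=\xi$. Take $\gamma\notin P(\Q)$, with last row $(r_1,r_2,r_3)$. Then $(r_1,r_2)\neq0$. Its stabilizer in $U$ is $U_\gamma=\{u(x):r_1x_1+r_2x_2=0\}$. The group $\gamma U_\gamma\gamma^{-1}$ lies in $Q$ and maps onto a rational conjugate of $N_H$ in $Q/U$. The contribution of the $U(\Q)$-orbit of $\gamma$ to $E_U$ has an inner integral over $[U_\gamma]$. This integral vanishes because $\ff$ is cuspidal, which proves the claim.

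On the support of $\xi$, Haar measure modulo the center is $c_T\,d_\ell q\,dx\,d\sigma$, where $c_T\asymp\prod_{p\in T}(1+p^{-1}+p^{-2})^{-1}$. Let $F^x$ be the right translate of $F$ by $\bar u(x)$. Unfolding gives
\[
\|E\|^2\asymp_f c_T\|w\|^2\|\beta\|^2,\qquad \langle F,E\rangle=c_T\int\mathcal P(F^x,w)\overline{\beta(x)}\,dx .
\]
Since $\beta$ is arbitrary, Cauchy--Schwarz yields
\[
\int|\mathcal P(F^x,w)|^2dx\ll c_T^{-1}\|F\|^2\|w\|^2 .
\]
The integrand is $\Lambda$-invariant. So the integral over $\R^2$ alone satisfies the same bound multiplied by $I$. Apply this to $F$ and to its derivatives of order at most two along $\bar u(\R^2)$. Sobolev's inequality on $\R^2$ then bounds the value at $x=0$.\EndProof

\subsection{Unfolding}\label{ssec:unfold}

Let $\Phi\in\pi$ be a factorizable smooth vector. If $r=3$, put $\varphi=\Phi$. If $r=4$, let $U'=\{u'(x)\}$ be the unipotent radical of type $(3,1)$ in $\GL_4$. For $g\in G(\A)$ put
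\[
\Psi_\Phi(g)=\int_{(\Q\backslash\A)^3}\Phi(u'(x)\diag(g,1))\psi(-x_3)\,dx,\qquad\varphi=|\det|^{-1/2}\,\Psi_\Phi .
\]
In both cases $\varphi$ is left $Q(\Q)$-invariant. Cuspidality gives
\[
\varphi_U=0,\qquad \varphi_\psi(g)=\sum_{y\in\Q^\times}W(a(y)g),
\]
where $W=\prod W_v$ is the Whittaker function of $\Phi$ multiplied by $|\det|^{(3-r)/2}$.

Given $\rho\in C_c^\infty(\R_{>0})$, we choose $\Phi$ as follows. Write $v(h)$ for the last row of $h\in H$.
\begin{itemize}
\item For $p\notin S$, take the spherical vector. Then $W_p(a(p^i)d(p^j))=p^{-i-j}A(p^i,p^j)$.
\item For $p\in S$, start from the essential vector. It is $H(\Z_p)$-invariant, with $W_p(a(p^i))=p^{-i}\lambda_\pi(p^i)$ \cite{M}. Convolution along $U(\Q_p)$ multiplies $W_p(h)$ by any Schwartz function of $v(h)$. We use it to restrict $v(h)$ to a small neighborhood of $(0,1)$.
\item At infinity, the restrictions of Whittaker functions to $H(\R)$ include all of $C_c^\infty(N_H\backslash H,\psi)$ \cite{J}. Choose $\phi$ of integral one, supported close to $(0,1)$. Take $W_\infty(h)=0$ for $\det h<0$, and otherwise
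\[
W_\infty(h)=\rho(\det h)\,\phi(v(h))\,(\det h)^{3/2}\Big/\,\overline{\theta_\psi(h)W_\kappa(h)} .
\]
The denominator is nonzero on the support, by Proposition \ref{theta}(2).
\end{itemize}
Define
\begin{equation}\label{Sigma}
\Sigma(X)=\sum_{m\ge1}\ \sum_{(n,S)=1}\frac{A(m,n^2)c(m)\chi(n)^2}{m^{1/2}\,n}\,\rho\Big(\frac{mn^4}X\Big).
\end{equation}

\begin{proposition}\label{unfold}
There is a constant $C\neq0$, independent of $w$, such that
\[
\mathcal P(\varphi\bar\theta,w)=C\int_0^\infty\Sigma(1/y)\,w(y)\,\frac{dy}y .
\]
\end{proposition}

\Pf The group $H(\Q)$ permutes the nontrivial characters of $[U]$ transitively. The stabilizer of $u(x)\mapsto\psi(x_2)$ is $N_H(\Q)a(\Q^\times)$. By Parseval's formula,
\[
(\varphi\bar\theta)_U(h)=\sum_{\gamma\in N_H(\Q)a(\Q^\times)\backslash H(\Q)}\varphi_\psi(\gamma h)\overline{\theta_\psi(\gamma h)} .
\]
Unfold this sum, and then apply Parseval's formula on $[N_H]$, where $\theta_\psi$ is constant. Both steps converge absolutely, by Cauchy--Schwarz and the rapid decay of $\ff$. We obtain
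\begin{equation}\label{unf}
\mathcal P(\varphi\bar\theta,w)=\int_{N_H(\A)\backslash H(\A)}W(h)\,\overline{\theta_\psi(h)W_\ff(h)}\,w(|\det h|)\,|\det h|^{-1/2}dh .
\end{equation}

By Proposition \ref{theta}(3) and the choices at $S$, the finite part of this integral is a constant times a sum over $h_{\rm fin}=a(m)_{\rm fin}\,d(n^2)^S$. Here $m\ge1$, $(n,S)=1$, and the superscript omits the primes of $S$. The measure, $W$, $\overline{\theta_\psi}$, $\overline{W_\ff}$ and $|\det|^{-1/2}$ contribute, in this order,
\[
m,\qquad\frac{A(m,n^2)}{mn^2},\qquad\frac1{m^{1/2}n},\qquad\frac{c(m)\chi(n)^2}{m^{1/2}},\qquad m^{1/2}n^2 .
\]
Their product is the coefficient in \eqref{Sigma}. In the coordinates $y=\det h$ and $v=v(h)$, the measure on $N_H(\R)\backslash H(\R)$ is $y^{-2}dy\,dv$. So the Archimedean integral is
\[
\int\rho(y)\,w\Big(\frac y{mn^4}\Big)\frac{dy}y=\int\rho(mn^4y)\,w(y)\frac{dy}y .
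\]
\EndProof

\section{The Convolution}\label{sec:conv}

\subsection{GL$(3)$: Analytic Continuation}

\begin{theorem}\label{thm:cont}
Let $r=3$. The series $D(s)$ continues meromorphically to $\mathbb C$, and it is holomorphic for $\operatorname{Re}s\ge\frac12$. For every $\rho\in C_c^\infty(\R_{>0})$,
\[
\sum_{m\ge1}\ \sum_{(n,S)=1}A(m,n^2)\,c(m)\,\chi(n)^2\,n\,\rho(mn^4/X)=o(X^{1/2}).
\]
\end{theorem}

\Pf Put $F=\varphi\bar\theta$. The cusp form $\varphi$ and its derivatives are bounded, so $\|F\|_{(2)}<\infty$. Propositions \ref{bessel} and \ref{unfold} give, by duality,
\begin{equation}\label{L2}
\int_0^\infty|\Sigma(X)|^2\,\frac{dX}X<\infty .
\end{equation}
The same holds for $X\Sigma'(X)$, which is the sum \eqref{Sigma} for the weight $-y\rho'(y)$. Hence $\Sigma(X)\to0$ as $X\to\infty$. Replacing $\rho(y)$ by $y^{1/2}\rho(y)$ gives the stated estimate.

Let $\tilde\rho$ be the Mellin transform of $\rho$. For $\operatorname{Re}s>1$,
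\[
\int_0^\infty\Sigma(X)X^{1/2-s}\frac{dX}X=D(s)\,\tilde\rho(s-\tfrac12).
\]
The function $\Sigma$ vanishes near zero. By \eqref{L2}, the left side therefore belongs to the Hardy space $H^2$ of the half-plane $\operatorname{Re}s>\frac12$. Since $\rho$ is arbitrary, $D$ is holomorphic there, and a meromorphic continuation of $D$ can have no pole on the boundary.

It remains to construct the continuation. Let $\sigma\in\widetilde{\mathrm{SO}}(3)$ and let $\operatorname{Re}s$ be large. The computation of Proposition \ref{unfold} gives
\begin{equation}\label{zeta}
\int_{[H]}F_U(h\sigma)\overline{\ff(h)}\,|\det h|^{s-1}dh=C\,D(s)\,Z(s,\sigma),
\end{equation}
where
\[
Z(s,\sigma)=\int_{N_H(\R)\backslash H(\R)^+}W_\infty(h\sigma)\,\overline{\theta_\psi(h\sigma)W_\kappa(h)}\,(\det h)^{s-1}dh .
\]
We have $Z(s,1)=\tilde\rho(s-\frac12)$. So if $\rho\ne0$, there is a finite function $\beta$ on $\widetilde{\mathrm{SO}}(3)$ such that $Z_\beta(s)=\int Z(s,\sigma)\beta(\sigma)\,d\sigma$ is not identically zero.

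By \cite[\S4]{JS2}, $W_\infty(a(y_1)d(y_2)\sigma)$ is a finite sum of terms of the following form: a product of powers of $y_i$ and $\log y_i$, times a Schwartz function of $(y_1,y_2,\sigma)$. Together with Proposition \ref{theta}(2),(4), this expresses $Z_\beta(s)$ as a sum of Tate integrals in $y_1$ and $\sqrt{y_2}$. Hence $Z_\beta$ is meromorphic on $\mathbb C$.

Now integrate \eqref{zeta} against $\beta$. Up to a nonzero constant, the left side is the unfolded form of
\begin{equation}\label{period}
\int_{Z(\A)G(\Q)\backslash G(\A)}\varphi(g)\,\overline{\theta(g)}\,\overline{E(g,\bar s)}\,dg .
\end{equation}
Here $E$ is an Eisenstein series on $\widetilde G$, induced from $P$ and the cuspidal representation generated by $\ff$. Its section is spherical outside $S$ and is supported near the identity coset at the primes of $S$. At infinity it is the $\widetilde{\mathrm{SO}}(3)$-finite vector determined by $\beta$. This Eisenstein series is meromorphic on $\mathbb C$ and of moderate growth \cite[IV.1]{MW}. Since $\varphi$ decays rapidly, \eqref{period} is meromorphic. Dividing by $Z_\beta(s)$ continues $D(s)$.\EndProof

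\subsection{GL$(3)$: Removing the Sum over $n$}

\begin{theorem}\label{thm:47}
Let $r=3$. For every $\rho\in C_c^\infty(\R_{>0})$,
\[
\sum_{m\ge1}\lambda_\pi(m)c(m)\rho(m/X)\ll X^{4/7+\varepsilon}.
\]
Consequently $\sum\lambda_\pi(m)c(m)m^{-s}$ continues holomorphically to $\operatorname{Re}s>4/7$.
\end{theorem}

\Pf Let $\Sigma^0(X)$ be the part of \eqref{Sigma} with $n=1$. We must show that $\Sigma^0(X)\ll X^{1/14+\varepsilon}$. Let $\Sigma_{k_1,k_2}$ be the sum \eqref{Sigma} with $A_{k_1,k_2}$ in place of $A$. M\"obius inversion and Lemma \ref{hecke} give
\begin{equation}\label{sieve}
\Sigma^0(X)=\sum_{\substack{k\ll X^{1/4}\\(k,S)=1}}\frac{\mu(k)\chi(k)^2}k\sum_{k=k_0k_1k_2}\gamma\,\Sigma_{k_1,k_2}(X/k^4).
\end{equation}

We first bound $\Sigma_{k_1,k_2}$. Translate $\varphi$ on the right by $a(p^{-1})\in H(\Q_p)$ for each $p\mid k_1$, and by $d(p^{-1})$ for each $p\mid k_2$. Call the result $\varphi'$. The other factors in \eqref{unf} are $H(\Z_p)$-invariant, so we may average the translated $W_p$ over $H(\Z_p)$. The double coset of $a(p^{-1})$ consists of the $p+1$ cosets represented by
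\[
\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}1&0\\0&p^{-1}\end{pmatrix}\quad(x\bmod p),\qquad\begin{pmatrix}p^{-1}&0\\0&1\end{pmatrix}.
\]
For $p\mid k_1$, the factor $A(p^i,p^j)$ is therefore replaced by
\[
\frac p{p+1}\big(A(p^{i+1},p^{j-1})+A(p^{i-1},p^j)\big).
\]
For $p\mid k_2$, it is replaced by $pA(p^i,p^{j-1})$. Only $i,j\ge0$ contribute, because of the supports of $W_\ff$ and $\theta_p$. So Proposition \ref{unfold} holds for $\varphi'$, with $\Sigma$ replaced by $k_2\prod_{p\mid k_1}\frac p{p+1}\,\Sigma_{k_1,k_2}$.

The sup norms of $\varphi'$ and its derivatives equal those of $\varphi$. The function $\varphi'\bar\theta$ satisfies the hypotheses of Proposition \ref{bessel}, with $T=S\cup\{p\mid k_1k_2\}$ and $I\ll k_1k_2^2$. As in \eqref{L2}, this bounds the $L^2$ norms of $\Sigma_{k_1,k_2}$ and $X\Sigma_{k_1,k_2}'$. Hence
\begin{equation}\label{unif}
\sup_X|\Sigma_{k_1,k_2}(X)|\ll k_1^{1/2}(k_1k_2)^\varepsilon .
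\end{equation}

For $p\notin S$, let $\tau_p$ be the largest absolute value of a Satake parameter. By unitarity the three absolute values are $\tau_p,1,\tau_p^{-1}$. Thus
\[
|A(p^i,p^j)|\le(i+j+1)^3\tau_p^{i+j},\qquad\tau_p\le|\lambda_\pi(p)|+2.
\]
By \eqref{RS}, the series $\sum_p\tau_p^2p^{-1-\varepsilon}$ converges. We also have $\tau_p\le p^{2/5}$ \cite{LRS}. Let $1\le Y\le X$. By \eqref{unif}, the terms of \eqref{sieve} with $k_1\le Y$ contribute
\begin{equation}\label{small}
\ll X^\varepsilon\sum_{\substack{k_0k_1k_2\ll X\\k_1\le Y}}\mu(k_0k_1k_2)^2\,\frac{|A(1,k_0^2)A(1,k_1)|}{k_0\,k_1^{1/2}\,k_2}\ll X^{2\varepsilon} Y^{1/2}.
\end{equation}

We estimate the remaining terms absolutely. On the support of $\rho$ we have $m(kn)^4\asymp X$. So these terms contribute
\begin{equation}\label{large}
\ll X^{1/2+\varepsilon}Y^{-3}\sum_m\frac{B(m)|c(m)|}{m^{1+\varepsilon}},\qquad B(m)=\sum_{k_0,k_1,k_2,n}\frac{|\gamma\,A_{k_1,k_2}(m,n^2)|}{(k_0k_2n)^3},
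\end{equation}
where $k_0k_1k_2$ is squarefree and $k_0k_1k_2n$ is prime to $S$. Write $B(m)=\prod_pB_p(\operatorname{ord}_pm)$. For $p\mid k_1$, the local factor of $A_{k_1,k_2}$ vanishes at $i=j=0$. The bounds above therefore give, for $p\notin S$,
\[
B_p(0)=1+O(\tau_p^3p^{-3}),\qquad B_p(i)\ll(i+1)^3\tau_p^i .
\]
For $p\in S$ we have $B_p(i)=|\lambda_\pi(p^i)|$. It follows that the Euler product $\sum B(m)^2m^{-1-\varepsilon}$ converges. By Cauchy--Schwarz and \eqref{RS}, so does the sum in \eqref{large}.

We have shown that $\Sigma^0(X)\ll X^{2\varepsilon}(Y^{1/2}+X^{1/2}Y^{-3})$. Take $Y=X^{1/7}$. The continuation follows by a Mellin transform.\EndProof

One application concerns ternary quadratic forms. The sum below has about $X^{3/2}$ terms, and \eqref{RS} alone bounds it by $X^{5/4+\varepsilon}$. The analogous sum with a constant polynomial, and with shifts, was studied by Sun \cite{Su} using the circle method.

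\begin{corollary}
Let $r=3$, and let $\mathcal H$ be a homogeneous harmonic polynomial of positive degree on $\R^3$. Then
\[
\sum_{0\neq x\in\Z^3}\lambda_\pi(|x|^2)\,\mathcal H(x/|x|)\,\rho(|x|^2/X)\ll X^{23/28+\varepsilon}.
\]
\end{corollary}

\Pf The series $\sum\mathcal H(x)e^{2\pi i|x|^2z}$ is a cusp form of weight $\frac32+\deg\mathcal H$. Its normalized coefficients satisfy $\sum_{|x|^2=m}\mathcal H(x/|x|)=m^{1/4}c(m)$. Apply Theorem \ref{thm:47}.\EndProof

\subsection{GL$(4)$}

For $r=4$, the function $\varphi$ is not invariant under $G(\Q)$, so Proposition \ref{bessel} does not apply. We use instead the equidistribution of expanding horospheres. Fix a nonnegative $w_1\in C_c^\infty(\R_{>0})$. For a function $\mathcal F$ on $[\GL_j]$, write $\mathcal F^0(g)=\int_{[\SL_j]}\mathcal F(g'g)\,dg'$. This depends only on $\det g$. Below, $\eta>0$ and $b$ denote absolute constants, which may change from line to line.

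\begin{lemma}\label{equi}
Let $\mathcal F$ be a function on $[\GL_4]$ that is invariant under the center and under the principal congruence subgroup of level $q$. Suppose that its Archimedean derivatives of order at most $b$ are bounded by $M$. Then, for $X\ge1$,
\[
\Big(\int_{[G]}|\mathcal F_{U'}(g)-\mathcal F^0(g)|^3\,w_1(X|\det g|)\,dg\Big)^{1/3}\ll Mq^bX^{-\eta}.
\]
\end{lemma}

\Pf This is Margulis' thickening argument, as in \cite{KM}. Modulo $G(\Q)$, write $g=t\,g_1\sigma$. Here $t\asymp X^{-1/3}$ is a real scalar, $g_1$ lies in a Siegel set of $\SL_3(\R)$, and $\sigma\in G(\widehat\Z)$. Then $\mathcal F_{U'}(g)$ is an average over a closed $U'(\R)$-orbit in $\Gamma(q)\backslash\SL_4(\R)$, expanded by $\diag(t,t,t,1)$. The volume of this space, the size of the orbit before expansion, and the inverse injectivity radius along it are all $\ll(q\|g_1\|)^b$.

Thicken the orbit by a ball of radius $\epsilon$ in the opposite parabolic subgroup. This changes the average by $O(M\epsilon)$. It also turns the average into a matrix coefficient against a function of Sobolev norm $\ll(q\|g_1\|/\epsilon)^b$. Matrix coefficients orthogonal to the constants decay at a rate independent of $q$, by property (T) \cite{C}. Optimizing $\epsilon$ gives
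\[
|\mathcal F_{U'}(g)-\mathcal F^0(g)|\ll M(q\|g_1\|)^bX^{-\eta}.
\]
The difference is always at most $2M$, and the set $\|g_1\|>Y$ has measure $\ll Y^{-\eta}$. Taking $Y$ to be a small power of $X$ proves the lemma.\EndProof

\begin{theorem}\label{thm:GL4}
There is an absolute constant $\delta>0$ such that, for $r=4$ and every $\rho\in C_c^\infty(\R_{>0})$,
\[
\sum_{m\ge1}\lambda_\pi(m)c(m)\rho(m/X)\ll X^{1-\delta}.
\]
\end{theorem}

\Pf \emph{Step 1: reduction to a period.} Every test function on $\R_{>0}$ is a finite sum of convolutions of two test functions \cite{DM}. So it suffices to treat the weights produced by Proposition \ref{unfold} when $w$ is replaced by $w(X\,\cdot)$.

Choose $\Phi$ as in Subsection \ref{ssec:unfold}. For squarefree $k$ prime to $S$, let $\Phi_k$ be its average over $\prod_{p\mid k}u(p^{-2}\Z_p^2)$. This restricts $v(h)$ to $p^2\Z_p^2$ for $p\mid k$, and so it restricts \eqref{Sigma} to $k\mid n$. The form $\Phi_k$ has level $O(k^4)$, and its derivatives are bounded uniformly in $k$. Write $\Psi=\Psi_{\Phi_k}$. We will prove that
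\begin{equation}\label{goal}
\mathcal P_k:=\int_{[Q]}\Psi(q)\overline{\theta(q)}\,\overline{\ff(q)}\,w(X|\det q|)\,d_\ell q\ll k^bX^{1/2-\eta},
\end{equation}
where $\ff$ is extended trivially across $U$. This implies the theorem. Indeed, detect $n=1$ by $\sum_{k\mid n}\mu(k)$. Use \eqref{goal} for $k$ up to a small power of $X$, and use \eqref{tail} with the divisor bound for larger $k$.

\emph{Step 2: unipotent averaging.} Let $u_t=u(0,t)\in U(\R)$. For a large parameter $L$ put
\[
\mathcal A(g)=\frac1L\int_0^L(\Psi\bar\theta)(gu_t)\,dt .
\]
Right translation by $u_t$ preserves $d_\ell q$, $\ff$ and $\det$. So we may replace $\Psi\bar\theta$ by $\mathcal A$ in $\mathcal P_k$.

Take $w_1\ge|w|$. Let $\|\cdot\|_*$ be the $L^2$ norm on $Q(\Q)\backslash Q(\R)G(\A_{\rm fin})$, for left Haar measure weighted by $w_1(X|\det|)$. This norm is invariant under right translation by $u_t$. The function $|\mathcal A|$ is invariant under a principal congruence subgroup of level $O(k^4)$. Cauchy--Schwarz therefore gives
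\begin{equation}\label{CS}
|\mathcal P_k|^2\ll X\int_{[Q]}|\mathcal A|^2\,w_1(X|\det q|)\,d_\ell q\ll k^bX\|\mathcal A\|_*^2 .
\end{equation}

\emph{Step 3: thickening.} For $\Phi',\Phi''\in\pi$ and an integrable function $\mathcal G$ on $Z(\A)\backslash[G]$, Parseval's formula on $[U']$ gives
\begin{equation}\label{fold}
\int_{Q(\Q)\backslash G(\A)}\Psi_{\Phi'}\overline{\Psi_{\Phi''}}\,\mathcal G\,w_1(X|\det g|)\,dg=\int_{[G]}(\Phi'\overline{\Phi''})_{U'}\,\mathcal G\,w_1(X|\det g|)\,dg .
\end{equation}
For $\xi\in\R^3$ near $e_3$, let $g_\xi\in\SL_3(\R)$ have rows $e_1/\xi_3$, $e_2$, $\xi$. In the coordinates $qg_\xi$, Haar measure on $G(\R)$ is $d_\ell q\,d\xi$.

Let $\Phi'$ be a derivative of $\Phi_k$ of bounded order. Let $\theta'$ be either such a derivative of $\theta$ or the constant $1$. With $\Phi''=\Phi'$ and $\mathcal G=|\theta'|^2$, the right side of \eqref{fold} is $O(1)$. Sobolev's inequality in $\xi$ then gives
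\begin{equation}\label{apriori}
\|\Psi_{\Phi'}\overline{\theta'}\|_*\ll1,
\end{equation}
uniformly in $k$ and $X$. The same holds after right translation by bounded elements of $\widetilde{\SL}_3(\R)$.

Suppose that $|\xi-e_3|\le L^{-3}$ and $0\le t\le L$. Then $g_\xi u_t=u_t(1+O(L^{-1}))$. By \eqref{apriori},
\begin{equation}\label{close}
\|\mathcal A(\cdot\,g_\xi)-\mathcal A\|_*\ll L^{-1},\qquad\|\Psi(\cdot\,g_\xi u_t)\|_*\ll1 .
\end{equation}
Let $\phi\ge0$ be a rescaled bump function of integral one on this ball of $\xi$. Put $\mathcal G_{t,t'}(g)=\overline{\theta(gu_t)}\theta(gu_{t'})$. Averaging over $\xi$ and expanding the square gives
\[
\|\mathcal A\|_*^2\ll L^{-2}+L^{-2}\int_0^L\!\!\int_0^L|J_{t,t'}(\mathcal G_{t,t'})|\,dt\,dt',
\]
where
\[
J_{t,t'}(\mathcal G)=\int_{Q(\Q)\backslash G(\A)}\Psi(gu_t)\overline{\Psi(gu_{t'})}\,\phi(e_3g_\infty)\,\mathcal G(g)\,w_1(X|\det g|)\,dg .
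\]

\emph{Step 4: the two parts of $\mathcal G=\mathcal G_{t,t'}$.} The function $\mathcal G^0$ factors through a fixed finite quotient of the idele class group. Each of its values is a matrix coefficient of a fixed $\widetilde{\mathrm{SO}}(3)$-finite vector in a unitary representation of $\widetilde{\SL}_3(\R)$. This representation is genuine, so it has no invariant vectors. By \cite{C}, we have $\mathcal G^0\ll(1+|t-t'|)^{-\eta}$. With \eqref{close} this gives
\[
J_{t,t'}(\mathcal G^0)\ll(1+|t-t'|)^{-\eta}.
\]

Next, right translation of a form by $u'(x)\in U'(\R)$ multiplies its function $\Psi(g)$ by $e^{2\pi i\,e_3g_\infty x}$. Hence $\Psi(gu_t)\phi(e_3g_\infty)=\Psi_{\Phi'}(g)$, where $\Phi'$ is obtained from $\Phi_k$ by translating by $u_t$ and convolving along $U'(\R)$ with $\hat\phi$. Let $\Phi''$ be the translate of $\Phi_k$ by $u_{t'}$. Then $\mathcal F=\Phi'\overline{\Phi''}$ satisfies the hypotheses of Lemma \ref{equi}, with $M\ll L^b$ and $q\ll k^4$.

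The function $\mathcal G-\mathcal G^0$ is orthogonal to all functions of the determinant. It is bounded in $L^{3/2}$, uniformly in $t$ and $t'$, by Proposition \ref{theta}(1). So \eqref{fold}, H\"older's inequality and Lemma \ref{equi} give
\[
J_{t,t'}(\mathcal G-\mathcal G^0)=\int_{[G]}(\mathcal F_{U'}-\mathcal F^0)(\mathcal G-\mathcal G^0)\,w_1(X|\det g|)\,dg\ll(kL)^bX^{-\eta}.
\]
Altogether $\|\mathcal A\|_*^2\ll L^{-\eta}+(kL)^bX^{-\eta}$. Take $L$ to be a small power of $X$. Then \eqref{CS} gives \eqref{goal}.\EndProof

\end{document}
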